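\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Mordell's inverse problem]{The constant in Mordell's inverse problem is exponential in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every lattice of determinant one in $\R^d$ has an origin-symmetric box with edges parallel to the axes, volume at least $6^{-d}$, and no non-zero lattice points inside. This determines the order of growth in the inverse problem to Minkowski's linear forms theorem posed by Mordell in 1937. The previous bound was $2^dd^{-d/2}$. We also prove that the largest normalized volume of a lattice Delaunay simplex in $\R^d$ is $d^{d/2}e^{O(d)}$.
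\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many extremal problems about lattices ask how large a body of a given shape can be if it avoids lattice points. The largest empty sphere of a lattice defines its covering density, and the largest sphere centered at the origin with no other lattice points inside defines its packing density. Exact answers are known in a few dimensions. Most recently, Garber \cite{Gar26} determined the thinnest lattice sphere covering of $\R^6$. Here we consider two classical questions about empty bodies, one on boxes and one on spheres, for which even the order of growth in the dimension was unknown.

For $b=(b_1,\ldots,b_d)$ with positive entries, let
$$B(b):=\{x\in\R^d:\ |x_i|<b_i \text{ for } i=1,\ldots,d\}.$$
The box $B(b)$ is {\it admissible} for a $d$-dimensional lattice $\Lambda$ if $B(b)\cap\Lambda=\{0\}$. The {\it Mordell constant} of $\Lambda$ is
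$$m(\Lambda):=\sup\left\{\frac{b_1\cdots b_d}{\det\Lambda}:\ B(b)\text{ is admissible for }\Lambda\right\}.$$
In other words, $m(\Lambda)$ is the supremum of the densities of packings by $\Lambda$-translates of an axis-parallel box. Minkowski's linear forms theorem states that $m(\Lambda)\leq1$. Mordell \cite{Mor37} asked whether this theorem has a converse that holds for every lattice.

\begin{problem}\label{prob:mordell}
Estimate $m_d:=\inf_\Lambda m(\Lambda)$, the infimum being taken over all lattices in $\R^d$.
\end{problem}

In the plane, $m_2=\frac12+\frac1{2\sqrt5}\approx0.7236$. Siegel showed that $m_d>0$ for every $d$, see Davenport's note \cite{Dav37}, and Hlawka \cite{Hla50} obtained the explicit bound $m_d\geq (d!)^{-1}2^{-d(d-1)/2}$ in 1950. We refer to \cite[Sec.~24]{GL87} for these results and for small dimensions. In 2016, Shapira and Weiss \cite{SW16} proved $m_d\geq d^{-d/2}$, confirming a conjecture of Ramharter. As far as we know, this is the best lower bound to date. On the other side, direct sums of planar lattices give an upper bound that decays only exponentially.

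We show that exponential decay is the truth.

\begin{thm}\label{thm:main}
Every lattice $\Lambda\subset\R^d$ satisfies $m(\Lambda)>12^{-d}$. The sequence $m_d^{1/d}$ converges, and
$$\frac1{12}\leq\lim_{d\to\infty}m_d^{1/d}\leq\sqrt{m_2}<0.851.$$
\end{thm}

Thus, for any real linear forms $\ell_1,\ldots,\ell_d$ in $d$ variables with determinant $1$, there are positive weights $w_1,\ldots,w_d$ with product $1$ such that
$$\max_i\, w_i|\ell_i(z)|\geq\frac1{12}\qquad\text{for all } z\in\Z^d\setminus\{0\}.$$
By Minkowski's theorem, for any such weights the left-hand side is at most $1$ for some $z\neq 0$.

Our second question concerns empty spheres. The first step of Garber's proof bounds the volumes of the Delaunay simplices of a thin six-dimensional covering and shows that these simplices are unimodular \cite[Sec.~6]{Gar26}. Let $V_d$ be the largest normalized volume of a Delaunay simplex of any $d$-dimensional lattice. Lov\'asz proved that $V_d\leq 2^dd!/\binom{2d}{d}=d^{d}e^{O(d)}$, see \cite[Ch.~14]{DL97}, and Santos, Sch\"urmann, and Vallentin \cite{SSV07} showed that $V_d$ grows super-exponentially. We determine the leading term of $\log V_d$.

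\begin{thm}\label{thm:delaunay}
For all sufficiently large $d$,
$$\left(\frac{d}{2\pi e}\right)^{d/2}\leq V_d\leq\sqrt{e(d+1)}\left(\frac{2ed}{\pi}\right)^{d/2}.$$
The upper bound holds for every $d$.
\end{thm}

The new part of Theorem~\ref{thm:delaunay} is the upper bound. It is deduced from a recent estimate of the covering radius by Letwin, Reis, and Rothvoss \cite{LRR26}.

The proof of Theorem~\ref{thm:main} starts, as in \cite{SW16}, by rescaling the coordinates so that the lattice becomes stable. A stable lattice has no non-zero vectors shorter than $1$, so the cube with half-side $d^{-1/2}$ is admissible. No larger cube works in general, as the lattice spanned by a normalized Hadamard matrix shows. We use instead a random box with sides of constant order and allow it to contain exponentially many lattice points. A longest of these points is the center of a smaller box that contains no other lattice points, and one averaging argument shows that the smaller box loses only an exponential factor in volume.

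Several ideas come from earlier work. Symmetric regions centered at extremal lattice points go back to Macbeath \cite{Mac52}. A random choice followed by removal of one maximal object is used in Bourgain's proof \cite{Bou85} of Pisier's characterization of Sidon sets. To count lattice points we need a reverse Minkowski inequality, and we derive one with an explicit constant by combining the methods of Regev and Stephens-Davidowitz \cite{RS17,RS24} with the density used in \cite{LRR26}.

The paper has the following structure. Section~\ref{sec:stable} collects the facts about stable lattices that we use. In Section~\ref{sec:proof} we deduce Theorem~\ref{thm:main} from three lemmas, which are proved in Section~\ref{sec:lemmas}. Section~\ref{sec:volume} contains the proof of Theorem~\ref{thm:delaunay}. In Section~\ref{sec:remarks} we give a consequence for locally optimal sphere coverings and list what remains open.

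\subsection*{Statement of AI use} The results were obtained and the text was written by {\tt Claude}. The proofs involve no computer calculations.

\section{Stable lattices and Gaussian mass}\label{sec:stable}

\subsection{Stable lattices}

A sublattice may have any rank, and its determinant is computed in its linear span. A sublattice $\Lambda'\subseteq\Lambda$ is {\it primitive} if it is the intersection of $\Lambda$ with a subspace. In that case $\Lambda/\Lambda'$ denotes the projection of $\Lambda$ onto the orthogonal complement of this subspace, and $\det\Lambda=\det\Lambda'\cdot\det(\Lambda/\Lambda')$.

\begin{defin}
A lattice is {\it stable} if its determinant is $1$ and each of its non-zero sublattices has determinant at least $1$. It is {\it strictly stable} if, in addition, each non-zero sublattice of smaller rank has determinant greater than $1$.
\end{defin}

The following properties are standard; see \cite[Sec.~2]{RS24}.

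\begin{lem}\label{lem:stable}
\leavevmode
\begin{enumerate}
\item In the space of lattices of determinant $1$ in $\R^d$, the stable lattices form a compact set and the strictly stable lattices form an open set.
\item If $\Lambda$ is stable but not strictly stable, then it has a non-zero primitive sublattice $\Lambda'$ of smaller rank such that $\Lambda'$ and $\Lambda/\Lambda'$ are stable.
\item Every lattice $\Lambda$ has a {\it canonical filtration} $\{0\}=\Lambda_0\subset\Lambda_1\subset\ldots\subset\Lambda_k=\Lambda$ by primitive sublattices. There are numbers $0<r_1<\ldots<r_k$ such that each lattice $r_j^{-1}(\Lambda_j/\Lambda_{j-1})$ is stable.
\end{enumerate}
\end{lem}

Shapira and Weiss \cite{SW16} proved that the closure of every orbit of the diagonal group contains a stable lattice. We use the following strengthening.

\begin{thm}[Solan \cite{Sol19}]\label{thm:solan}
For every lattice $\Lambda\subset\R^d$ of determinant $1$, there is a diagonal matrix $D$ with positive diagonal entries and $\det D=1$ such that $D\Lambda$ is stable.
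\end{thm}

Let $R(\Lambda)$ be the covering radius of $\Lambda$, that is, the largest distance from a point of its linear span to $\Lambda$. The next theorem is not used in the proof of Theorem~\ref{thm:main}. It is the case of the Euclidean ball in \cite[Thm.~1.2]{LRR26}, which applies because the dual of a stable lattice is stable.

\begin{thm}[Letwin, Reis, Rothvoss]\label{thm:LRR}
Every stable lattice $\Lambda$ of rank $d$ satisfies $R(\Lambda)^2\leq\frac{2e}{\pi}d$.
\end{thm}

\subsection{Gaussian mass and inertia matrix}

For a discrete set $S\subset\R^d$, let $\rho(S):=\sum_{v\in S}e^{-\pi|v|^2}$.

\begin{defin}
The {\it Gaussian inertia matrix} of a lattice $L\subset\R^d$ is the positive definite matrix
$$M_L:=\frac{2\pi}{\rho(L)}\sum_{v\in L}e^{-\pi|v|^2}vv^t.$$
\end{defin}

Let $L^*$ be the dual lattice. Poisson summation gives
\begin{equation}\label{eq:poisson}
\rho(L)\det L=\rho(L^*),\qquad\text{and}\qquad \rho(L+x)\leq\rho(L)\ \text{ for all }x\in\R^d.
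\end{equation}
Apply the first identity to $e^{tH}L$, where $H$ is symmetric, and take the logarithmic derivative at $t=0$. The result is $-\tr(HM_L)+\tr H=\tr(HM_{L^*})$, and therefore
\begin{equation}\label{eq:dual}
M_L+M_{L^*}=I_d.
\end{equation}

{\bf Notations.} We write $|x|$ for the Euclidean norm and $\kappa_d$ for the volume of the unit ball in $\R^d$. Stirling's formula gives $\kappa_d\leq(\pi d)^{-1/2}(2\pi e/d)^{d/2}$. The {\it normalized volume} of a simplex with vertices $v_0,\ldots,v_d\in\Lambda$ is $|\det(v_1-v_0,\ldots,v_d-v_0)|/\det\Lambda$.

\section{Proof of the main theorem}\label{sec:proof}

We use the following three statements from Section~\ref{sec:lemmas}.

\begin{itemize}
\item Lemma~\ref{lem:longest}: if $u$ is a longest vector of a lattice $L$ in the box $B(b)$, then the box with half-sides $b_i-|u_i|$ is admissible for $L$.
\item Lemma~\ref{lem:density}: there are a probability density $q$ on $(0,\infty)$ and a constant $K<1.124$ such that $\int_x^\infty(b-x)^{-1/5}q(b)\,db=Ke^{-x^2}$ for all $x\geq0$.
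\item Lemma~\ref{lem:mass}: if $\Lambda\subset\R^d$ is stable and $s>0$, then $\rho(\sqrt s\,\Lambda)\leq(1+1/s)^{d/2}$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The constant $m(\Lambda)$ does not change if $\Lambda$ is multiplied by a positive diagonal matrix. By Theorem~\ref{thm:solan}, we may therefore assume that $\Lambda$ is stable. Put $L=2\sqrt\pi\,\Lambda$, so that $m(L)=m(\Lambda)$ and $\det L=(2\sqrt\pi)^d$. Lemma~\ref{lem:mass} with $s=4$ gives
\begin{equation}\label{eq:mass}
\sum_{v\in L}e^{-|v|^2}\leq\left(\frac54\right)^{d/2}.
\end{equation}

Choose $b_1,\ldots,b_d$ independently with density $q$, and consider the sum
$$F(b):=\sum_{v\in L\cap B(b)}\ \prod_{i=1}^d\bigl(b_i-|v_i|\bigr)^{-1/5}.$$
All terms are non-negative, so we can compute the expectation one lattice vector at a time. By independence, Lemma~\ref{lem:density}, and \eqref{eq:mass},
$$\E F(b)=\sum_{v\in L}\prod_{i=1}^d\int_{|v_i|}^\infty\bigl(b_i-|v_i|\bigr)^{-1/5}q(b_i)\,db_i=K^d\sum_{v\in L}e^{-|v|^2}\leq K^d\left(\frac54\right)^{d/2}.$$

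Fix $b$ with $F(b)\leq K^d(5/4)^{d/2}$. The set $L\cap B(b)$ is finite and contains the origin, so it has a longest vector $u$. The term of $F(b)$ that corresponds to $u$ does not exceed the whole sum. Hence
$$\prod_{i=1}^d\bigl(b_i-|u_i|\bigr)\geq F(b)^{-5}\geq\left(K^5\left(\frac54\right)^{5/2}\right)^{-d}.$$
By Lemma~\ref{lem:longest}, the box with half-sides $b_i-|u_i|$ is admissible for $L$. Dividing by $\det L$, we obtain
$$m(\Lambda)\geq\left(2\sqrt\pi\,K^5\left(\frac54\right)^{5/2}\right)^{-d}>(3.545\cdot1.795\cdot1.747)^{-d}>12^{-d}.$$

It remains to consider the limit. A box in $\R^{a}\times\R^{c}$ is admissible for a direct sum $\Lambda'\oplus\Lambda''$ exactly when its two factors are admissible for $\Lambda'$ and $\Lambda''$. Thus $m(\Lambda'\oplus\Lambda'')=m(\Lambda')m(\Lambda'')$ and $m_{a+c}\leq m_am_c$. By Fekete's lemma, $m_d^{1/d}$ converges to its infimum, which lies between $\frac1{12}$ and $\sqrt{m_2}$.
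\end{proof}

\section{Auxiliary lemmas}\label{sec:lemmas}

\subsection{A longest vector in a box}

\begin{lem}\label{lem:longest}
Let $L\subset\R^d$ be a lattice, and let $u$ have the largest Euclidean norm among the vectors of $L\cap B(b)$. Then $B(b_1-|u_1|,\ldots,b_d-|u_d|)$ is admissible for $L$.
\end{lem}

\begin{proof}
Suppose that $w\in L$ and $|w_i|<b_i-|u_i|$ for all $i$. Then both $u+w$ and $u-w$ belong to $L\cap B(b)$. By the choice of $u$,
$$2|u|^2+2|w|^2=|u+w|^2+|u-w|^2\leq2|u|^2,$$
so $w=0$.
\end{proof}

\subsection{Distribution of the sides}

The density we need is a fractional derivative of the Gaussian function.

\begin{lem}\label{lem:density}
Let $p=\frac15$. The function
$$q(b):=\frac{2p}{\Gamma(1+p/2)}\int_b^\infty(t-b)^{p-1}\,te^{-t^2}\,dt$$
is a probability density on $(0,\infty)$, and for all $x\geq0$,
$$\int_x^\infty(b-x)^{-p}q(b)\,db=Ke^{-x^2},\qquad\text{where}\quad K=\frac{\pi p}{\sin(\pi p)\,\Gamma(1+p/2)}<1.124.$$
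\end{lem}

\begin{proof}
The function $q$ is positive. Since $\int_0^t(t-b)^{p-1}db=t^p/p$, changing the order of integration gives
$$\int_0^\infty q(b)\,db=\frac2{\Gamma(1+p/2)}\int_0^\infty t^{1+p}e^{-t^2}dt=1.$$
For $t>x$, Euler's beta integral gives $\int_x^t(b-x)^{-p}(t-b)^{p-1}db=\pi/\sin(\pi p)$. Hence
$$\int_x^\infty(b-x)^{-p}q(b)\,db=\frac{2p}{\Gamma(1+p/2)}\cdot\frac\pi{\sin(\pi p)}\int_x^\infty te^{-t^2}dt=Ke^{-x^2}.$$
The bound on $K$ follows from $\pi/5<0.6284$, $\sin(\pi/5)>0.58778$, and $\Gamma(1.1)>0.95135$.
\end{proof}

\subsection{Gaussian mass of a stable lattice}

We first bound the Gaussian mass by the determinant of the inertia matrix. Inequality \eqref{eq:RS} below is a special case of the main result of \cite{RS17}, and we include its proof. The function $1/Z$ in the proof is, up to a constant factor, the density considered in \cite{LRR26}.

\begin{lem}\label{lem:det}
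Every lattice $L\subset\R^d$ satisfies $\rho(L^*)\leq(\det M_L)^{-1/2}$.
\end{lem}

\begin{proof}
For $x\in\R^d$ and a parity class $c\in L/2L$, put
$$Z(x):=\sum_{v\in L}e^{-\pi|v|^2+2\pi\langle x,v\rangle},\qquad Z_c(x):=\sum_{w\in c}e^{-\pi|w|^2/2+\pi\langle x,w\rangle}.$$
The map $(v,v')\mapsto(v+v',v-v')$ is a bijection from $L\times L$ onto the set of pairs of vectors from one parity class. This gives
$$Z(x)Z(y)=\sum_cZ_c(x+y)Z_c(x-y).$$
In particular,
$$Z(x)^2=\sum_cZ_c(2x)Z_c(0),\qquad Z(2x)Z(0)=\sum_cZ_c(2x)^2,\qquad Z(0)^2=\sum_cZ_c(0)^2,$$
and the Cauchy--Schwarz inequality implies
\begin{equation}\label{eq:RS}
Z(x)^4\leq Z(2x)Z(0)^3.
\end{equation}

Let $\varphi(x)=\log(Z(x)/Z(0))$. Then \eqref{eq:RS} reads $\varphi(2x)\geq4\varphi(x)$. The function $\varphi$ is smooth and even, and $\varphi(x)=\pi x^tM_Lx+O(|x|^4)$ near the origin. Therefore, for every $x$,
$$\varphi(x)\geq\lim_{k\to\infty}4^k\varphi(2^{-k}x)=\pi x^tM_Lx.$$

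On the other hand, $1/Z(x)=e^{-\pi|x|^2}/\rho(L+x)$. The sum of this function over any coset of $L$ is $1$, so its integral over $\R^d$ is $\det L$. Using $Z(0)=\rho(L)$ and \eqref{eq:poisson}, we get
$$\rho(L^*)=\rho(L)\det L=\int_{\R^d}e^{-\varphi(x)}dx\leq\int_{\R^d}e^{-\pi x^tM_Lx}dx=(\det M_L)^{-1/2}.$$
\end{proof}

Now we maximize over stable lattices, following \cite{RS24}.

\begin{lem}\label{lem:mass}
If $\Lambda$ is a stable lattice of rank $d$ and $s>0$, then
$$\rho(\sqrt s\,\Lambda)\leq\left(1+\frac1s\right)^{d/2}.$$
\end{lem}

\begin{proof}
We fix $s$ and use induction on $d$. By Lemma~\ref{lem:stable}(1), we may assume that $\Lambda$ maximizes the continuous function $\rho(\sqrt s\,\Lambda)$ among stable lattices in $\R^d$. There are two cases, and for $d=1$ only the second one occurs.

{\bf Case 1.} The lattice $\Lambda$ is not strictly stable. Take $\Lambda'$ from Lemma~\ref{lem:stable}(2) and split $\Lambda$ into cosets of $\Lambda'$. The inequality in \eqref{eq:poisson}, applied in the linear span of $\Lambda'$, gives
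$$\rho(\sqrt s\,\Lambda)\leq\rho(\sqrt s\,\Lambda')\,\rho\bigl(\sqrt s\,(\Lambda/\Lambda')\bigr).$$
Both factors are bounded by the induction hypothesis, and the claim follows.

{\bf Case 2.} The lattice $\Lambda$ is strictly stable. Put $L=\sqrt s\,\Lambda$. If $H$ is symmetric with trace zero, then $e^{tH}\Lambda$ is stable for all small $t$. Hence the derivative of $\log\rho(e^{tH}L)$ vanishes at $t=0$, that is, $\tr(HM_L)=0$. It follows that $M_L=\sigma I_d$ for some $\sigma$. By \eqref{eq:dual}, $M_{L^*}=(1-\sigma)I_d$ and $0<\sigma<1$. Lemma~\ref{lem:det}, applied to $L^*$ and to $L$, gives
$$\rho(L)\leq(1-\sigma)^{-d/2}\qquad\text{and}\qquad\rho(L)=s^{-d/2}\rho(L^*)\leq(s\sigma)^{-d/2}.$$
If $\sigma\leq\frac1{1+s}$, then $1-\sigma\geq\frac s{1+s}$, and otherwise $s\sigma>\frac s{1+s}$. So one of the two bounds proves the claim.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

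\section{Volume bound for Delaunay simplices}\label{sec:volume}

The {\it Dirichlet--Voronoi polytope} of $\Lambda\subset\R^d$ is
$$P(\Lambda):=\{x\in\R^d:\ |x|\leq|x-v|\text{ for all }v\in\Lambda\}.$$
A $d$-dimensional simplex with vertices in $\Lambda$ is a {\it Delaunay simplex} if its closed circumscribed ball contains no other points of $\Lambda$.

Consider the canonical filtration of $\Lambda$ from Lemma~\ref{lem:stable}(3). Let $W_j$ be the linear span of $\Lambda_j/\Lambda_{j-1}$, and let $d_j=\dim W_j$. Then $\R^d$ is the orthogonal sum of $W_1,\ldots,W_k$, and $\det\Lambda=\prod_jr_j^{d_j}$. We denote the component of $x$ in $W_j$ by $x^{(j)}$ and put $C=2e/\pi$.

\begin{lem}\label{lem:ellipsoid}
Every $x\in P(\Lambda)$ satisfies
\begin{equation}\label{eq:partial}
\sum_{i=1}^j|x^{(i)}|^2\leq C\sum_{i=1}^jd_ir_i^2\qquad\text{for } j=1,\ldots,k,
\end{equation}
and
\begin{equation}\label{eq:ellipsoid}
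\sum_{j=1}^k\frac{|x^{(j)}|^2}{r_j^2}\leq Cd.
\end{equation}
\end{lem}

\begin{proof}
The polytope $P(\Lambda)$ is defined by the inequalities $2\langle x,v\rangle\leq|v|^2$ for $v\in\Lambda$. The inequalities with $v\in\Lambda_j$ involve only the projection $y=x^{(1)}+\ldots+x^{(j)}$, and they say that the origin is a point of $\Lambda_j$ nearest to $y$. Hence $|y|\leq R(\Lambda_j)$.

To find a point of $\Lambda_j$ close to a given point, we can first choose the nearest layer parallel to $\Lambda_{j-1}$ and then the nearest lattice point in this layer. This shows that $R(\Lambda_j)^2\leq R(\Lambda_{j-1})^2+R(\Lambda_j/\Lambda_{j-1})^2$. The last term is at most $Cd_jr_j^2$ by Theorem~\ref{thm:LRR}, and \eqref{eq:partial} follows.

Multiply the $j$th inequality in \eqref{eq:partial} by $r_j^{-2}-r_{j+1}^{-2}$ for $j<k$, and by $r_k^{-2}$ for $j=k$. These multipliers are positive, and the sum of the resulting inequalities is \eqref{eq:ellipsoid}.
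\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:delaunay}]
Let $S$ be a Delaunay simplex of $\Lambda$ with circumcenter $c$. Each vertex $v$ of $S$ is a lattice point nearest to $c$, so $v-c\in P(\Lambda)$. Let $T$ be the linear map that divides $W_j$ by $r_j$. By \eqref{eq:ellipsoid}, the simplex $T(S-c)$ lies in a ball of radius $\sqrt{Cd}$. Since $\det T=1/\det\Lambda$, the normalized volume of $S$ equals $d!$ times the volume of $T(S-c)$. The largest simplex in a ball is regular, so the normalized volume of $S$ is at most
$$\sqrt{d+1}\left(1+\frac1d\right)^{d/2}(Cd)^{d/2}\leq\sqrt{e(d+1)}\,(Cd)^{d/2}.$$

For the lower bound we use the usual Minkowski--Hlawka averaging. Consider the root lattice $\mathsf A_d$ of integer vectors in $\R^{d+1}$ with coordinate sum zero. It has determinant $\sqrt{d+1}$ and covering radius at most $\sqrt d$. The simplex $S$ with vertices $0$ and $e_i-e_{d+1}$, $i=1,\ldots,d$, is a Delaunay simplex of $\mathsf A_d$ of normalized volume $1$. Its closed circumscribed ball $B_S$ has radius $\sqrt{d/(d+1)}\leq1-\frac1{2d+2}$.

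Let $d$ be large, and choose a prime $N$ with $\frac1{2\kappa_d}\leq N\leq\frac1{\kappa_d}$. Then $\frac{\sqrt d}N\leq\frac1{2d+2}$, so the Dirichlet--Voronoi polytopes of $\frac1N\mathsf A_d$ centered at points of $B_S$ lie in a ball of radius $1$. Hence $B_S$ contains at most $N^d\kappa_d/\sqrt{d+1}$ points of $\frac1N\mathsf A_d$.

Let $\Lambda$ be chosen uniformly among the lattices that contain $\mathsf A_d$ with index $N$. These lattices correspond to the lines in the $\mathbb F_N$-vector space $\frac1N\mathsf A_d/\mathsf A_d$, so a given point of $\frac1N\mathsf A_d\setminus\mathsf A_d$ belongs to $\Lambda$ with probability $\frac{N-1}{N^d-1}\leq N^{1-d}$. The expected number of points of $\Lambda\setminus\mathsf A_d$ in $B_S$ is thus at most $N\kappa_d/\sqrt{d+1}<1$. For some $\Lambda$ there are no such points, and $S$ is a Delaunay simplex of this lattice. Its normalized volume is
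$$N\geq\frac1{2\kappa_d}\geq\left(\frac d{2\pi e}\right)^{d/2}.$$
\end{proof}

\section{Remarks on sphere coverings and open questions}\label{sec:remarks}

Lemma~\ref{lem:ellipsoid} also limits how bad a local optimum of the lattice sphere covering problem can be. Let $\Theta(\Lambda)=R(\Lambda)^d\kappa_d/\det\Lambda$ be the covering density.

\begin{prop}
If $\Lambda\subset\R^d$ is a local minimum of $\Theta$, then $\Theta(\Lambda)\leq(2e)^d$.
\end{prop}

\begin{proof}
Let $T_\varepsilon$ fix $W_1$ and multiply its orthogonal complement by $\sqrt{1-\varepsilon}$. The translates of $T_\varepsilon P(\Lambda)$ by $T_\varepsilon\Lambda$ cover the space, so \eqref{eq:partial} with $j=1$ gives
$$R(T_\varepsilon\Lambda)^2\leq\max_{x\in P(\Lambda)}\left((1-\varepsilon)|x|^2+\varepsilon|x^{(1)}|^2\right)\leq(1-\varepsilon)R(\Lambda)^2+\varepsilon Cd_1r_1^2.$$
By local minimality, the left-hand side is at least $(1-\varepsilon)^{1-d_1/d}R(\Lambda)^2$ for small $\varepsilon>0$. Comparing the derivatives at $\varepsilon=0$, we get
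$$R(\Lambda)^2\leq Cdr_1^2\leq Cd(\det\Lambda)^{2/d}.$$
Therefore $\Theta(\Lambda)\leq(Cd)^{d/2}\kappa_d\leq(2e)^d$.
\end{proof}

Exponential growth cannot be avoided here, since the lattice $\mathsf A_d^*$ is a local minimum \cite{Ble62} with density $(\pi e/6+o(1))^{d/2}$. Our methods do not locate the global minimum of $\Theta$. In particular, they say nothing about the seven-dimensional case discussed at the end of \cite{Gar26}.

Theorems~\ref{thm:main} and~\ref{thm:delaunay} determine orders of growth but not the bases of the exponential factors. Finding $\lim m_d^{1/d}$ remains open, and so does the corresponding question for $V_d^{2/d}/d$.

\begin{thebibliography}{99}

\bibitem{Ble62} M.~N.~Bleicher, Lattice coverings of $n$-space by spheres, {\it Canad. J. Math.}, {\bf 14} (1962), 632--650.

\bibitem{Bou85} J.~Bourgain, Sidon sets and Riesz products, {\it Ann. Inst. Fourier}, {\bf 35}:1 (1985), 137--148.

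\bibitem{Dav37} H.~Davenport, Note on a result of Siegel, {\it Acta Arith.}, {\bf 2} (1937), 262--265.

\bibitem{DL97} M.~M.~Deza and M.~Laurent, Geometry of cuts and metrics, Springer-Verlag, 1997.

\bibitem{Gar26} A.~Garber, The Vallentin lattice $\mathsf L_6^c$ gives the thinnest lattice sphere covering in dimension six, {\it arXiv preprint}, arXiv:2611.28562, 2026.

\bibitem{GL87} P.~M.~Gruber and C.~G.~Lekkerkerker, Geometry of numbers, 2nd ed., North-Holland, 1987.

\bibitem{Hla50} E.~Hlawka, \"Uber Gitterpunkte in Parallelepipeden, {\it J. Reine Angew. Math.}, {\bf 187} (1950), 246--252.

\bibitem{LRR26} B.~Letwin, V.~Reis, and T.~Rothvoss, Strongly log-concave measures and lattices, {\it arXiv preprint}, arXiv:2610.29238, 2026.

\bibitem{Mac52} A.~M.~Macbeath, A theorem on non-homogeneous lattices, {\it Ann. of Math.}, {\bf 56} (1952), 269--293.

\bibitem{Mor37} L.~J.~Mordell, Note on an arithmetical problem on linear forms, {\it J. London Math. Soc.}, {\bf 12} (1937), 34--36.

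\bibitem{RS17} O.~Regev and N.~Stephens-Davidowitz, An inequality for Gaussians on lattices, {\it SIAM J. Discrete Math.}, {\bf 31}:2 (2017), 749--757.

\bibitem{RS24} O.~Regev and N.~Stephens-Davidowitz, A reverse Minkowski theorem, {\it Ann. of Math.}, {\bf 199}:1 (2024), 1--49.

\bibitem{SSV07} F.~Santos, A.~Sch\"urmann, and F.~Vallentin, Lattice Delone simplices with super-exponential volume, {\it European J. Combin.}, {\bf 28}:3 (2007), 801--806.

\bibitem{SW16} U.~Shapira and B.~Weiss, Stable lattices and the diagonal group, {\it J. Eur. Math. Soc.}, {\bf 18}:8 (2016), 1753--1767.

\bibitem{Sol19} O.~N.~Solan, Stable and well-rounded lattices in diagonal orbits, {\it Israel J. Math.}, {\bf 234} (2019), 501--519. See also Theorem~1.2 in arXiv:1612.08765.

\end{thebibliography}
\end{document}
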